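\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[all,cmtip]{xy}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\an}{\mathrm{an}}
\newcommand{\cont}{\mathrm{cont}}
\newcommand{\Ka}{K^{\an}}
\newcommand{\ka}{k^{\an}}
\newcommand{\Kco}{K^{\cont}}
\newcommand{\Db}{D^{\mathrm b}}
\newcommand{\Dsg}{D_{\mathrm{sg}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ut}{\underline t}
\newcommand{\uX}{\underline X}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\prolim}[1]{\underset{#1}{\text{``}\lim\text{''}}\,}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}
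\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Pro}{Pro}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ca}{ca}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HN}{HN}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\title[\textit{K}-theory of non-archimedean rings without resolution]{\textit{K}-theory of non-archimedean rings without resolution of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that analytic and continuous $K$-theory agree for every regular affinoid algebra over every non-archimedean field, and for every regular Tate ring with a quasi-excellent ring of definition of finite dimension. Kerz, Saito and Tamme obtained this comparison assuming the existence of a regular model. We use annihilators of the singularity category instead. We also show that the comparison fails for general regular Tate rings, and that it characterizes regularity of affinoid algebras over a large class of discretely valued fields.
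\end{abstract}

\maketitle

\section{Introduction}

In this note we remove resolution of singularities from the comparison between the continuous and the analytic $K$-theory of non-archimedean rings. We start with the two definitions and the known results. The main theorem is stated in Subsection~\ref{intro.main}, and Subsection~\ref{intro.sharp} explains why its hypotheses are needed.

All rings are commutative, regular rings are noetherian, and Tate rings are complete. A non-archimedean field is a field which is complete for a non-trivial non-archimedean absolute value.

\subsection{Motivation: Regular models and pro-homotopy invariance}

Let $A$ be a Tate ring, $A_0\subset A$ a ring of definition, and $\pi\in A_0$ a topologically nilpotent unit of $A$. We write $K$ for non-connective $K$-theory, $\bar K$ for $K$-theory with support on $(\pi)$, and $k$, $\bar k$ for their connective covers. Morrow's continuous $K$-theory is the pro-spectrum
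\[
\Kco(A)=\cofib\big(\bar K(A_0)\to \prolim{n} K(A_0/(\pi^n))\big).
\]
Kerz, Saito and Tamme \cite{KST1} introduced a second theory which needs no model. Its connective version is
\[
\ka(A)=\prolim{j} k(A\langle\Delta_{\pi^j}\rangle),\qquad
A\langle\Delta^m_{\pi^j}\rangle=A\langle t_0,\dots,t_m\rangle/(t_0+\dots+t_m-\pi^j),
\]
where $k$ of a simplicial ring means the realization of the degree-wise $K$-theory. They also defined a Karoubi--Villamayor variant $KV^\an(A)$ and a non-connective variant $\Ka(A)$. Their constructions provide a comparison map
\[
c_A\colon \Kco(A)\to\Ka(A)
\]
of pro-spectra up to weak equivalence, see Subsection~\ref{sub.comp}. Their main result \cite[Thms.~1.1, 1.3, 6.19]{KST1} says that $c_A$ is a weak equivalence, and that $\ka(A)$ has the expected properties, if $A$ is regular and satisfies:
\begin{itemize}
\item[$(\dagger)_A$] For some noetherian ring of definition $A_0$ there is a regular scheme $X$, proper over $A_0$, with $X[1/\pi]=\Spec(A)$.
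\end{itemize}
For regular affinoid algebras over a discretely valued field this is known in residue characteristic zero. In positive residue characteristic it is an open case of resolution of singularities. Over a field like $\mathbb C_p$ the condition does not hold.

Condition $(\dagger)_A$ is used to show that $\Kco$ is pro-homotopy invariant, i.e.\ invariant with respect to the analytic affine line. Whether regularity alone implies this is recorded as an open problem by Dahlhausen, Yaylali and Zhou \cite[Sec.~1]{DYZ}, who prove pro-homotopy invariance for certain local Tate pairs. In degree zero the problem is the stable form of the non-archimedean Bass--Quillen question of \cite{KST3}. That paper settles the case of the Picard group of a smooth affinoid algebra, but needs a regular model for $K_0$. For invariance with respect to the algebraic affine line in the case of good reduction see \cite{Kim}.

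\subsection{The comparison theorem}\label{intro.main}

\begin{thm}\label{thm.main}
Let $A$ be a regular Tate ring such that
\begin{itemize}
\item[(a)] $A$ is an affinoid algebra over a non-archimedean field, or
\item[(b)] $A$ has a quasi-excellent ring of definition of finite Krull dimension.
\end{itemize}
Then $c_A\colon\Kco(A)\to\Ka(A)$ is a weak equivalence. Moreover:
\begin{itemize}
\item[(i)] The map $K_0(A)\to\ka_0(A)$ is an isomorphism of pro-groups.
\item[(ii)] We have
\[
\ka_1(A)\cong\prolim{n}K_1(A)/(1+\pi^nA_0)\cong\prolim{\rho}\GL(A)/\GL(A)_\rho,
\]
where $\GL(A)_\rho$ is generated by the $g$ with $\|(g-1)^n\|\rho^n\to0$.
\item[(iii)] We have $KV^\an_i(A)\cong\ka_i(A)\cong\Kco_i(A)$ for $i>0$.
\item[(iv)] For $i>0$ there is an exact sequence
\[
0\to\ka_i(A)\to\ka_i(A\langle t\rangle)\oplus\ka_i(A\langle t^{-1}\rangle)\to\ka_i(A\langle t,t^{-1}\rangle)\to\ka_{i-1}(A)\to0
\]
whose last surjection is canonically split.
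\item[(v)] For all $i\in\Z$ and $\ut=(t_1,\dots,t_m)$ the map
\[
\Kco_i(A)\to\prolim{\ut\mapsto\pi\ut}\Kco_i(A\langle\ut\rangle)
\]
is an isomorphism of pro-groups. In particular, this holds for $K_0$.
\end{itemize}
\end{thm}

The proof rests on a purely algebraic statement. If $R$ is a ring such that $R[1/\pi]$ is regular, then each element of $NK_i(R)$ is killed by the substitution $t\mapsto\pi^nt$ for some $n$, by Vorst's localization theorem \cite{Vor}. What we need is a single $n$ for all elements. In Theorem~\ref{thm.alg} we find such an $n$ whenever $R$ is stably coherent and a power of $\pi$ annihilates the singularity category of $R$. The uniformity comes from the fact that $K$-theory commutes with infinite products of categories, due to Carlsson and, in the form we use, to Kasprowski and Winges \cite{KW}.

In \cite[Sec.~4.2]{KST1} the same uniformity is deduced from a resolution by pro-cdh descent. Morrow \cite[App.]{CPT} also uses a resolution to bound the $p$-torsion of $NK$-groups. Products of categories and uniform regularity conditions occur in the work of Bartels and L\"uck on Nil-terms \cite{BL}.

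\subsection{Necessity of the hypotheses}\label{intro.sharp}

One would like to have Theorem~\ref{thm.main} for all regular Tate rings. This is false, even if there is a noetherian ring of definition of finite dimension. So the problem of \cite{DYZ} has a negative answer for general regular adic spaces.

\begin{thm}\label{thm.counter}
There is a regular Tate ring $A$ with a two-dimensional noetherian ring of definition such that
\[
K_0(A)\to\prolim{t\mapsto\pi t}K_0(A\langle t\rangle)
\]
is not an isomorphism, and neither $\ka_0(A)$ nor $\Ka_0(A)$ is isomorphic to a constant pro-group. In particular, $\Kco(A)$ and $\Ka(A)$ are not weakly equivalent.
\end{thm}

Regularity is needed as well. In fact, we prove the following analytic analog of Vorst's conjecture. It applies for instance over all non-archimedean local fields.

\begin{thm}\label{thm.converse}
Let $\kappa$ be a complete discretely valued field. If $\kappa$ has characteristic $p>0$, assume $[\kappa:\kappa^p]<\infty$. For an affinoid $\kappa$-algebra $A$ the following are equivalent:
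\begin{enumerate}
\item $A$ is regular.
\item $c_{A\langle t_1,\dots,t_m\rangle}$ is a weak equivalence for every $m\ge0$.
\item Assertion {\rm(v)} of Theorem~\ref{thm.main} holds for $A$.
\end{enumerate}
\end{thm}

\begin{rmk}
We do not know whether Theorem~\ref{thm.converse} holds over all non-archimedean fields. Nor do we treat rings of definition of infinite Krull dimension, which $(\dagger)_A$ allows but which do not occur for affinoid algebras.
\end{rmk}

\subsection{Overview of sections}

Section~\ref{sec.sing} contains preliminaries on singularity categories and the condition $(\ast)$ which replaces $(\dagger)_A$. We verify this condition for regular affinoid algebras in Section~\ref{sec.aff}. In Section~\ref{sec.alg} we show that it implies pro-homotopy invariance of algebraic $K$-theory, and in Section~\ref{sec.comp} we deduce the comparison. Theorems~\ref{thm.counter} and~\ref{thm.converse} are proved in Sections~\ref{sec.counter} and~\ref{sec.converse}.

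\begin{proof}[Proof of Theorem~\ref{thm.main}]
The assertions do not depend on the choice of $A_0$ and $\pi$. By Proposition~\ref{prop.aff} in case (a), and by Proposition~\ref{prop.qe} in case (b), we can choose them such that $(\ast)_{A_0,\pi}$ holds. Now Theorem~\ref{thm.comp} shows that $c_A$ is a weak equivalence, Corollary~\ref{cor.conn} gives (i)--(iv), and Lemmas~\ref{lem.H} and~\ref{lem.starH} give (v).
\end{proof}

\section{Singularity categories}\label{sec.sing}

\subsection{Coherent rings}\label{sub.coh}

Over a non-discretely valued field, rings of definition are not noetherian, so we work with coherent rings. A ring $R$ is \emph{stably coherent} if $R[t_1,\dots,t_m]$ is coherent for all $m\geq 0$. This property passes to finitely presented algebras and to localizations.

For a coherent ring $R$ let $\Db(R)$ be the stable $\infty$-category of complexes of $R$-modules with bounded and finitely presented homology. The \emph{singularity category} \cite{Buc} is the Verdier quotient
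\[
\Dsg(R)=\Db(R)/\Perf(R).
\]
By $\Hom$ we denote morphisms in the homotopy category.

An object of $\Db(R)$ is represented by a complex $F$ of finite free modules with $F_i=0$ for $i\ll0$. Let $F_{\ge n}$ be the quotient of $F$ by its terms of degree $<n$. The map $F\to F_{\ge n}$ is an equivalence in $\Dsg(R)$, and for large $n$ the homology of $F_{\geq n}$ is concentrated in degree $n$. So every object of $\Dsg(R)$ is a shift of a finitely presented module, and this module can be replaced by any of its syzygies.

\begin{lem}\label{lem.flat}
For a flat homomorphism $R\to R'$ of coherent rings and $X,Y\in\Dsg(R)$ we have
\[
\Hom_{\Dsg(R)}(X,Y)\otimes_RR'\cong\Hom_{\Dsg(R')}(X\otimes_RR',Y\otimes_RR').
\]
\end{lem}

\begin{proof}
Represent $Y$ by $F$ as above. For a perfect complex $P$ we have $\Hom(P,F_{\ge n})=0$ if $n\gg0$. Hence the maps $F\to F_{\ge n}$ are cofinal among the maps out of $F$ with perfect fibre, and
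\[
\Hom_{\Dsg(R)}(X,Y)=\colim_n\Hom_{\Db(R)}(X,F_{\ge n}).
\]
Each group on the right commutes with flat base change, as one sees by representing $X$ by a complex of finite free modules.
\end{proof}

\subsection{The affine line}

We write $X[t]=X\otimes_RR[t]$. The second part of the next lemma is the coherent version of Quillen's homotopy invariance of $G$-theory, compare \cite{Swa}.

\begin{lem}\label{lem.line}
Let $R$ be stably coherent.
\begin{itemize}
\item[(i)] Every object of $\Dsg(R[t])$ is the cofibre of a morphism $X[t]\to Y[t]$ with $X,Y\in\Dsg(R)$.
\item[(ii)] The map $K_i(\Db(R))\to K_i(\Db(R[t]))$ is bijective for $i\ge0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $q\colon\bP\to\Spec(R)$ be the projective line. As $R[t]$ is coherent, the complexes on $\bP$ with bounded and finitely presented homology are the bounded pseudo-coherent complexes. Call their category $\Db(\bP)$. The derived functor $q_*$ maps $\Db(\bP)$ to $\Db(R)$ by \cite[Thm.~2.5.4]{TT}. The Koszul resolution of the diagonal of $\bP$ gives a functorial cofibre sequence
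\begin{equation}\label{eq.beil}
\big(q^*q_*(E(-1))\big)(-1)\to q^*q_*E\to E,\qquad E\in\Db(\bP).
\end{equation}
A finitely presented $R[t]$-module extends to a finitely presented sheaf $E$ on $\bP$: homogenize a presentation matrix. Restricting \eqref{eq.beil} to the affine line proves (i).

By the theorem of the heart \cite{Bar}, the groups in (ii) are the $K$-groups $G_i$ of the abelian categories of finitely presented modules, and similarly for $\bP$. Quillen's localization and d\'evissage theorems for abelian categories \cite[\S5]{Qui} give an exact sequence
\[
\cdots\to G_i(R)\xrightarrow{\infty_*}G_i(\bP)\to G_i(R[t])\to\cdots\to G_0(R[t])\to0.
\]
The sequence \eqref{eq.beil} is a semi-orthogonal decomposition, so the functors $q^*$ and $q^*(-)(-1)$ identify $G_i(\bP)$ with $G_i(R)^2$. Since $\infty_*X$ is the cofibre of $(q^*X)(-1)\to q^*X$, the map $\infty_*$ becomes $(1,-1)$. This proves (ii).
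\end{proof}

\subsection{Annihilators}

We say that $a\in R$ \emph{annihilates} an object $X$ of $\Dsg(R)$ if $a\cdot\mathrm{id}_X=0$ in $\Hom(X,X)$. If $a$ and $b$ annihilate two terms of a cofibre sequence, then $ab$ annihilates the third. For a ring $R$ and an element $\pi\in R$ we consider the following condition:
\begin{itemize}
\item[$(\ast)_{R,\pi}$] $R$ is stably coherent, and there is an $N$ such that $\pi^N$ annihilates every object of $\Dsg(R)$.
\end{itemize}

\begin{lem}\label{lem.perm}
If $(\ast)_{R,\pi}$ holds and $R'$ is a localization of $R[t_1,\dots,t_m]$, then $(\ast)_{R',\pi}$ holds.
\end{lem}

\begin{proof}
For $R'=R[t]$ the exponent $2N$ works by Lemma~\ref{lem.line}(i). If $R'$ is a localization of $R$, then every finitely presented $R'$-module comes from a finitely presented $R$-module, so $N$ works.
\end{proof}

The next proposition is a known consequence of a theorem of Aoki, compare \cite[Thm.~4.6]{Liu}.

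\begin{prop}\label{prop.qe}
If $R$ is quasi-excellent of finite Krull dimension and $R[1/\pi]$ is regular, then $(\ast)_{R,\pi}$ holds.
\end{prop}

\begin{proof}
By \cite{Aok} there are $G\in\Db(R)$ and $n\ge1$ such that every object of $\Db(R)$ is a retract of an iterated extension of $n$ finite sums of shifts of $G$. The complex $G[1/\pi]$ is perfect. By Lemma~\ref{lem.flat} some power $\pi^e$ annihilates $G$ in $\Dsg(R)$. Take $N=en$.
\end{proof}

\section{Affinoid algebras}\label{sec.aff}

In this section we verify condition $(\ast)$ for regular affinoid algebras over an arbitrary non-archimedean field. That Jacobian ideals annihilate cohomology is a familiar principle for noetherian algebras, see \cite{Wan}, \cite{IT}. We need a version for coherent rings and for arbitrary derivations, because a regular affinoid algebra need not be smooth.

\subsection{Cohomology annihilators}

For a coherent ring $R$ let $\ca(R)$ be the set of $a\in R$ for which there is an $n\ge1$ with $a\Ext^n_R(M,M')=0$ for all finitely presented modules $M,M'$. Passing to syzygies, one sees that every larger $n$ works too. So $\ca(R)$ is an ideal.

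An element $a\in\ca(R)$ annihilates every object of $\Dsg(R)$. Indeed, let $\Omega$ be an $(n-1)$-st syzygy of a finitely presented module, and choose an extension $0\to\Omega'\to F\to\Omega\to0$ with $F$ finite free. As $a$ kills its class, $a\cdot\mathrm{id}_\Omega$ factors through $F$.

\begin{lem}\label{lem.ca}
Let $S$ be a coherent ring and $a\in\ca(S)$.
\begin{itemize}
\item[(i)] If $J\subset S$ is a finitely generated ideal and $gJ=0$, then $ag^n\in\ca(S/J)$ for some $n$.
\item[(ii)] If $f\in S$ is a non-zero divisor and $D\colon S\to S$ is a derivation, then $aD(f)\in\ca(S/(f))$.
\end{itemize}
\end{lem}

\begin{proof}
Choose $n\ge2$ such that $a$ kills $\Ext^n_S$. Let $R$ be the quotient ring in question, and let $M,M'$ be finitely presented $R$-modules.

For (i) consider the spectral sequence
\[
E_2^{pq}=\Ext^p_R(\Tor_q^S(R,M),M')\Longrightarrow\Ext_S^{p+q}(M,M').
\]
The rows with $q>0$ are killed by $g$. So $g^n$ kills the kernel of the edge map $\Ext^n_R(M,M')\to\Ext^n_S(M,M')$, and (i) follows.

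For (ii) we use the operator of Eisenbud \cite{Eis}. Let $(F,\partial)$ be a resolution of $M$ by finite free $R$-modules. Lift the matrices $\partial$ to matrices $\tilde\partial$ between free $S$-modules $\tilde F_i$, and write $\tilde\partial^2=f\tilde\chi$. As $f$ is a non-zero divisor, $\tilde\chi$ commutes with $\tilde\partial$. Hence
\[
G_i=\tilde F_i\oplus\tilde F_{i-1},\qquad d(u,v)=(\tilde\partial u+fv,\,-\tilde\chi u-\tilde\partial v)
\]
is a complex. The map $G\to F$, $(u,v)\mapsto u\bmod f$, is a surjection of complexes. Its kernel is acyclic, since a cycle $(fu,v)$ equals $d(0,u)$. So $G$ is a free resolution of $M$ over $S$.

Let $\alpha\colon F_n\to M'$ be a cocycle. Then $a\alpha$ becomes a coboundary on $G$. Writing $\chi=\tilde\chi\bmod f$, this means that there are $\beta\colon F_{n-1}\to M'$ and $\gamma\colon F_{n-2}\to M'$ with
\[
a\alpha=\beta\partial-\gamma\chi,\qquad\gamma\partial=0.
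\]
Apply $D$ to the entries of $\tilde\partial^2=f\tilde\chi$ and reduce modulo $f$. We get $D(f)\chi=h\partial+\partial h$, where $h=D(\tilde\partial)\bmod f$. Therefore $aD(f)\alpha=(D(f)\beta-\gamma h)\partial$ is a coboundary.
\end{proof}

\subsection{Bounded derivations}

For the rest of the section let $\kappa$ be a non-archimedean field with ring of integers $\kappa_0$, and fix $\pi\in\kappa$ with $0<|\pi|<1$. Put
\[
S=\kappa_0\langle X_1,\dots,X_d\rangle,\qquad T=S[1/\pi].
\]
The following lemma is a form of Kiehl's construction of topological $p$-bases \cite{Kie}.

\begin{lem}\label{lem.der}
Assume that $\kappa$ has characteristic $p>0$ and a countable dense subset. For $p$-independent elements $a_1,\dots,a_r\in\kappa$ there are bounded derivations $\partial_i\colon\kappa\to\kappa$ with $\partial_i(a_j)=\delta_{ij}$.
\end{lem}

\begin{proof}
Such derivations exist on $\kappa^p(a_1,\dots,a_r)$. They are bounded, because this field is finite over the complete field $\kappa^p$. It remains to extend them.

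Let $E\subset\kappa$ be finite over $\kappa^p$, and let $\partial\colon E\to\kappa$ be a derivation vanishing on $\kappa^p$. Let $b\in\kappa\setminus E$ and $0<\theta<1$. As $E$ is closed, after subtracting an element of $E$ from $b$ we have $|b-e|\ge\theta|b|$ for all $e\in E$. Let $\beta$ be algebraic of degree $<p$ over $E$. Since $b$ is purely inseparable over $E$, all conjugates of $\beta$ have the same distance from $b$. Their mean lies in $E$. So $|b-\beta|\ge\theta|b|$, and hence $|b-\beta|\ge\theta\max(|b|,|\beta|)$. Factoring a polynomial of degree $<p$ into linear factors we obtain
\[
\Big|\sum_{i<p}e_ib^i\Big|\ge\theta^{p-1}\max_i|e_i||b|^i\qquad(e_i\in E).
\]
Extend $\partial$ to $E(b)$ by $\partial(b)=0$. By this inequality the operator norm grows at most by the factor $\theta^{1-p}$. Now adjoin the members of a countable dense subset one at a time, using numbers $\theta_n$ with $\prod_n\theta_n>0$, and extend to $\kappa$ by continuity.
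\end{proof}

This gives an analytic version of Nagata's Jacobian criterion.

\begin{lem}\label{lem.jac}
Assume that $\kappa$ has a countable dense subset. Let $\fm\subset T$ be a maximal ideal, and let $f_1,\dots,f_c\in\fm\cap S$ be linearly independent in $\fm/\fm^2$. Then there are derivations $D_1,\dots,D_c$ of $S$ and $h\in S\setminus\fm$ with $D_i(f_j)=\delta_{ij}h$.
\end{lem}

\begin{proof}
Put $L=T/\fm$. Each derivation of $S$ induces an $L$-linear form on $\fm/\fm^2$. We claim that these forms have no common zero other than $0$.

The ideal $\fn=\fm\cap\kappa[\uX]$ generates $\fm$ and has residue field $L$ \cite[7.1.1]{BGR}. So a non-zero class in $\fm/\fm^2$ is represented by some $f\in\fn\setminus\fn^2$. Let $F=\kappa$ in characteristic zero and $F=\F_p$ in characteristic $p$. Since $L$ is separable over $F$, we have $df\neq0$ in $\Omega_{\kappa[\uX]/F}\otimes L$ by \cite[Thm.~25.2]{Mat}. A basis of this vector space is given by the $dX_i$, together with the differentials of a $p$-basis of $\kappa$ in characteristic $p$. Hence $D(f)\notin\fm$, where $D$ is either some $\partial/\partial X_i$ or one of the derivations of Lemma~\ref{lem.der} acting on coefficients. After multiplication by a power of $\pi$, the derivation $D$ preserves $S$. This proves the claim.

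By the claim there are derivations $D_i'$ of $S$ such that $h=\det(D_i'(f_j))$ is not in $\fm$. Multiply the vector $(D_i')_i$ by the adjugate matrix.
\end{proof}

\subsection{Regular affinoid algebras}

We use two standard facts. A $\pi$-torsion free quotient of $S$ is defined by a finitely generated ideal \cite[Sec.~7.3]{Bos}, and $S$ is stably coherent \cite[Ch.~0, Sec.~9.2]{FK}. So every $\pi$-torsion free quotient of $S$ is stably coherent.

\begin{lem}\label{lem.Sreg}
We have $\ca(S)=S$.
\end{lem}

\begin{proof}
Let $\tilde\kappa$ be the residue field of $\kappa_0$, and let $\Omega$ be a first syzygy of a finitely presented $S$-module. It is flat over $\kappa_0$. So a free resolution of $\Omega$ stays a resolution after applying $-\otimes_{\kappa_0}\tilde\kappa$. Every maximal ideal $\fn$ of $S$ contains $\pi$, and hence $S/\fn$ is a module over $S\otimes_{\kappa_0}\tilde\kappa=\tilde\kappa[X_1,\dots,X_d]$. It follows that $\Tor_{d+1}^S(\Omega,S/\fn)=0$. The $d$-th syzygy of $\Omega$ is finitely presented, so it is projective.
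\end{proof}

\begin{prop}\label{prop.aff}
Every regular affinoid $\kappa$-algebra $A$ has a ring of definition $A_0$ which satisfies $(\ast)_{A_0,\pi}$.
\end{prop}

\begin{proof}
The condition is stable under finite products, so we may assume that $A$ is a domain. Write $A$ as a quotient of $T$, and let $A_0$ be the image of $S$.

\emph{First assume that $\kappa$ has a countable dense subset.} We show that $\ca(A_0)$ lies in no maximal ideal of $A$. It then contains a power of $\pi$, as required.

Let $\fm\subset T$ be the preimage of a maximal ideal of $A$, and put $\fp=\fm\cap S$, so that $S_\fp=T_\fm$. As $T_\fm$ and $A_\fm$ are regular, the kernel of $T_\fm\to A_\fm$ is generated by elements $f_1,\dots,f_c\in\fp$ which are linearly independent in $\fm/\fm^2$. Choose $D_i$ and $h$ as in Lemma~\ref{lem.jac}. Let $S_j$ be the image of $S$ in the regular local ring $T_\fm/(f_1,\dots,f_j)$. Each $S_j$ is a domain and a $\pi$-torsion free quotient of $S$. We have $S_0=S$ and, as $A$ is a domain, $S_c=A_0$.

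We prove by induction on $j$ that $\ca(S_j)\not\subset\fp S_j$. The case $j=0$ is Lemma~\ref{lem.Sreg}. Let $j<c$ and $a\in\ca(S_j)\setminus\fp S_j$. The derivation $D_{j+1}$ kills $f_1,\dots,f_j$, so it induces a derivation of $S_j$. The element $f_{j+1}$ is non-zero in $S_j$. Lemma~\ref{lem.ca}(ii) gives $ah\in\ca(S_j/(f_{j+1}))$. The kernel of $S_j/(f_{j+1})\to S_{j+1}$ is finitely generated and vanishes at $\fp$, so it is killed by some $g\in S\setminus\fp$. By Lemma~\ref{lem.ca}(i) we have $ahg^n\in\ca(S_{j+1})$ for some $n$. This completes the induction.

\emph{Now let $\kappa$ be arbitrary.} Suppose that for every $n$ there is a finitely presented $A_0$-module $M_n$ which is not annihilated by $\pi^n$ in $\Dsg(A_0)$. Finite presentations of $A_0$ and of all the $M_n$ involve only countably many elements of $\kappa$. Let $\kappa'$ be the closed subfield generated by these elements and $\pi$, and let $S'=\kappa_0'\langle\uX\rangle$. The same presentations define a quotient $A_0'$ of $S'$ with $A_0=A_0'\otimes_{S'}S$, and finitely presented $A_0'$-modules $M_n'$ with $M_n=M_n'\otimes_{A_0'}A_0$.

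The map $S'\to S$ is faithfully flat modulo $\pi$, and also after inverting $\pi$ \cite[Lem.~1.1.5]{Con}. As $\pi$ is a non-zero divisor in both rings, it is faithfully flat. Hence so is $A_0'\to A_0$. Thus $A_0'$ is $\pi$-torsion free and $A_0'[1/\pi]$ is a regular domain. By the first part, some $\pi^N$ annihilates all objects of $\Dsg(A_0')$. By flat base change it annihilates $M_N$, a contradiction.
\end{proof}

\section{Pro-homotopy invariance for algebraic \textit{K}-theory}\label{sec.alg}

For a functor $F$ from $R$-algebras to abelian groups we put
\[
N_mF(R)=\coker\big(F(R)\to F(R[t_1,\dots,t_m])\big),\qquad NF=N_1F.
\]
Evaluation at zero splits this off as a direct summand of $F(R[\ut])$. For $a\in R$ let $[a]$ be the endomorphism of $N_mF(R)$ induced by $\ut\mapsto a\ut$. We have $[ab]=[a][b]$. Moreover, $[a]=0$ if and only if $\ut\mapsto a\ut$ and $\ut\mapsto0$ induce the same endomorphism of $F(R[\ut])$.

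The $R$-algebra endomorphism $t\mapsto at$ of $R[t]$ factors as
\[
R[t]\to R[t,s]\to R[t,s]/(t-as)\cong R[s],
\]
so it has Tor-dimension at most one. Evaluation at zero has Tor-dimension at most one as well. For stably coherent $R$ the derived base change along these maps is therefore defined on $\Db$ and on $\Dsg$. So the groups $NK_i(\Db(R))$ and $NK_i(\Dsg(R))$ and their endomorphisms $[a]$ are defined in the same way.

We use three properties of the non-connective $K$-theory of small stable $\infty$-categories. It sends Verdier sequences to fibre sequences and commutes with filtered colimits \cite{BGT}, and it commutes with arbitrary products \cite[Thm.~1.3]{KW}.

\begin{prop}\label{prop.key}
If $(\ast)_{R,\pi}$ holds, then $[\pi]$ is nilpotent on $NK_i(\Dsg(R))$ for every $i$.
\end{prop}

\begin{proof}
Put $\bC=\Dsg(R)$ and $\bD=\Dsg(R[t])$. Let $a=\pi^N$ annihilate every object of $\bC$, and let $\phi\colon\bD\to\bD$ be the base change along $t\mapsto at$. There is a natural equivalence $\phi(X[t])\simeq X[t]$ for $X\in\bC$. By Lemma~\ref{lem.flat} we have
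\[
\Hom_\bD(X[t],Y[t])=\bigoplus_{l\ge0}\Hom_\bC(X,Y)\,t^l.
\]
Since $a$ kills $\Hom_\bC(X,Y)$, the action of $\phi$ on this group is
\begin{equation}\label{eq.phi}
\phi\Big(\sum_lf_lt^l\Big)=\sum_la^lf_lt^l=f_0.
\end{equation}
By Lemma~\ref{lem.line}(i) any $Z\in\bD$ is the cofibre of a morphism $\sum_lf_lt^l$. Hence
\begin{equation}\label{eq.phiobj}
\phi(Z)\simeq\cofib(f_0)[t].
\end{equation}

Now consider the exact functor
\[
\prod_\N\bC\longrightarrow\colim\Big(\prod_\N\bD\xrightarrow{\phi}\prod_\N\bD\xrightarrow{\phi}\cdots\Big)
\]
induced by $X\mapsto X[t]$. The formation of homotopy categories commutes with products and filtered colimits. In \eqref{eq.phi} and \eqref{eq.phiobj} one application of $\phi$ suffices, whatever the objects are, so both formulas apply to all factors at once. The first shows that our functor is fully faithful, and the second that it is essentially surjective. Passing to $K$-groups we get
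\[
\prod_\N K_i(\bC)\cong\colim_\phi\prod_\N K_i(\bD),\qquad\text{i.e.}\qquad
\colim_{[a]}\prod_\N NK_i(\Dsg(R))=0.
\]
If $[a]$ were not nilpotent, we could choose elements $x_n\in NK_i(\Dsg(R))$ with $[a]^nx_n\ne0$. The sequence $(x_n)_n$ would be non-zero in this colimit.
\end{proof}

\begin{thm}\label{thm.alg}
If $(\ast)_{R,\pi}$ holds, then $[\pi]$ is nilpotent on $N_mK_i(R)$ for all $i\in\Z$ and $m\ge1$. Equivalently,
\[
K_i(R)\to\prolim{\ut\mapsto\pi\ut}K_i(R[\ut])
\]
is an isomorphism of pro-groups.
\end{thm}

\begin{proof}
Let first $m=1$ and $i\ge0$. The Verdier sequences defining $\Dsg(R)$ and $\Dsg(R[t])$ give an exact sequence
\[
NK_{i+1}(\Dsg(R))\to NK_i(R)\to NK_i(\Db(R))
\]
compatible with $[\pi]$. The right group vanishes by Lemma~\ref{lem.line}(ii). So the assertion follows from Proposition~\ref{prop.key}.

By the Bass fundamental theorem \cite[Thm.~6.6]{TT} the group $NK_i(R)$ is a quotient of $NK_{i+1}(R[x,x^{-1}])$, compatibly with $[\pi]$. Lemma~\ref{lem.perm} and descending induction on $i$ settle the case $m=1$.

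For general $m$ apply this case to the rings $R[t_l:l\ne j]$, again using Lemma~\ref{lem.perm}. For large $n$ and every $j$, the substitutions $t_j\mapsto\pi^nt_j$ and $t_j\mapsto0$ agree on $K_i(R[\ut])$. Composing them for $j=1,\dots,m$ gives the result.
\end{proof}

\begin{cor}\label{cor.supp}
If $(\ast)_{R,\pi}$ holds, then $[\pi]$ is nilpotent on $N_m\bar K_i(R)$ for all $i$ and $m$.
\end{cor}

\begin{proof}
On $N_mK_i(R[1/\pi])$ the operator $[\pi]$ is invertible. It is also nilpotent, by Lemma~\ref{lem.perm} and Theorem~\ref{thm.alg}. So these groups vanish, and the localization sequence gives $N_m\bar K_i(R)\cong N_mK_i(R)$.
\end{proof}

\section{Continuous and analytic \textit{K}-theory}\label{sec.comp}

In this section $A$ is a Tate ring with ring of definition $A_0$ and topologically nilpotent unit $\pi\in A_0$. The passage from Corollary~\ref{cor.supp} to the comparison theorem follows \cite[Secs.~5.3, 6.3]{KST1}. We go through it, quoting only results which are proved there for all Tate rings.

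\subsection{Pro-homotopy invariance}

If $\pi$ is a non-zero divisor in a ring $R$, then $R$ and its $\pi$-adic completion $\hat R$ have the same perfect complexes with support on $(\pi)$. Indeed, both categories are generated by $R/(\pi)$, which has the same derived endomorphisms in both. Hence
\begin{equation}\label{eq.exc}
\bar K(R)\simeq\bar K(\hat R).
\end{equation}
Consider the following condition:
\begin{itemize}
\item[$(\mathrm H)_{A_0}$] For all $i$ and $m$ the operator $[\pi]$ is nilpotent on $N_m\bar K_i(A_0)$.
\end{itemize}

\begin{lem}\label{lem.H}
Condition $(\mathrm H)_{A_0}$ is equivalent to assertion {\rm(v)} of Theorem~\ref{thm.main} for $A$.
\end{lem}

\begin{proof}
By \cite[Prop.~5.4]{KST1} we can compute $\Kco(A)$ with $A_0$ and $\Kco(A\langle\ut\rangle)$ with $A_0\langle\ut\rangle$. For fixed $n$ the pro-ring formed by $A_0\langle\ut\rangle/(\pi^n)$ with transition maps $\ut\mapsto\pi\ut$ is isomorphic to $A_0/(\pi^n)$. So the defining cofibre sequence and \eqref{eq.exc} identify the cokernel of the split injection in (v) with the tower
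\[
\cdots\xrightarrow{[\pi]}N_m\bar K_{i-1}(A_0)\xrightarrow{[\pi]}N_m\bar K_{i-1}(A_0).
\]
This pro-group vanishes if and only if $[\pi]$ is nilpotent.
\end{proof}

Let $\mathcal R(A_0)$ be the collection of the rings $A_0\langle x_1,\dots,x_r,y_1^{\pm1},\dots,y_s^{\pm1}\rangle$ with $r,s\ge0$.

\begin{lem}\label{lem.starH}
If $(\ast)_{A_0,\pi}$ holds, then $(\mathrm H)_{C_0}$ holds for every $C_0\in\mathcal R(A_0)$.
\end{lem}

\begin{proof}
The ring $C_0$ is the completion of $R=A_0[\underline x,\underline y^{\pm1}]$. By \eqref{eq.exc} we have $N_m\bar K_i(C_0)\cong N_m\bar K_i(R)$. Apply Lemma~\ref{lem.perm} and Corollary~\ref{cor.supp}.
\end{proof}

\subsection{The comparison map}\label{sub.comp}

We recall the constructions of \cite{KST1}. A map of pro-spectra is a weak equivalence if it becomes invertible in the localization $\Pro(\Sp^+)$ of $\Pro(\Sp)$, where $\Sp^+$ denotes the bounded above spectra. The localization functor is exact and preserves colimits. For level-wise connective pro-spectra, weak equivalences are detected on homotopy pro-groups \cite[Sec.~2.2]{KST1}.

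For a functor $F$ with values in connective spectra put $F^\an(A_0)=\text{``}\lim_j\text{''}F(A_0\langle\Delta_{\pi^j}\rangle)$, and similarly for $A$. We use this for $k$, for $\bar k$, and for $K^{\GL}=\tau_{\ge1}k$. Put
\[
k^\cont(A_0)=\prolim{n}k(A_0/(\pi^n)),\qquad
k^{\cont,\an}(A_0)=\prolim{j,n}k(A_0\langle\Delta_{\pi^j}\rangle/(\pi^n)).
\]
Let $\tilde k^\cont$, $\tilde k^{\cont,\an}$, and $\tilde k^\an$ be the cofibres of $\bar k\to k^\cont$, of $\bar k^\an\to k^{\cont,\an}$, and of $\bar k^\an\to\ka$, respectively. There are natural maps
\[
\tilde k^\cont(A_0)\xrightarrow{\ \beta\ }\tilde k^{\cont,\an}(A_0)\xleftarrow{\ \alpha\ }\tilde k^\an(A_0)\longleftarrow K^{\GL,\an}(A).
\]
The analytic Bass construction of one of these functors $E$ is $E^{\mathrm B}=\colim_n\Lambda^nE$, where $\Lambda E(A_0)$ is the fibre of
\[
E(A_0\langle t\rangle)\sqcup_{E(A_0)}E(A_0\langle t^{-1}\rangle)\to E(A_0\langle t,t^{-1}\rangle).
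\]
By definition, $\Ka=(K^{\GL,\an})^{\mathrm B}$. The following facts hold for every Tate ring; all references are to \cite{KST1}.
\begin{itemize}
\item[(K1)] The maps $k^\cont\to k^{\cont,\an}$ and $\alpha$ are weak equivalences (Lem.~6.6, Prop.~6.7).
\item[(K2)] The maps $(\tilde k^\cont)^{\mathrm B}(A_0)\to\Kco(A)$ and $\Ka(A)\to(\tilde k^\an)^{\mathrm B}(A_0)$ are weak equivalences (Prop.~5.4, Lem.~6.14, Lem.~6.18(i)).
\item[(K3)] For $i>0$ there are natural isomorphisms $\tilde k_i^\cont(A_0)\cong\Kco_i(A)$ and $KV_i^\an(A)\cong K_i^{\GL,\an}(A)\cong\tilde k_i^\an(A_0)$ (Sec.~6.3, proofs of Lem.~6.13(i) and Lem.~7.5).
\item[(K4)] We have $K_0(A)\cong\Kco_0(A)$, and $\Kco$ has the split exact sequence of Theorem~\ref{thm.main}(iv) (Prop.~4.13, Sec.~5.2). The second and third pro-group in Theorem~\ref{thm.main}(ii) are $\Kco_1(A)$ and $KV_1^\an(A)$ (Lem.~5.5, Lem.~7.3).
\end{itemize}
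By (K1) and (K2) the composite $(\alpha^{\mathrm B})^{-1}\beta^{\mathrm B}$ defines a morphism
\[
c_A\colon\Kco(A)\to\Ka(A)
\]
in $\Pro(\Sp^+)$. It is natural in $A_0$. As the rings of definition form a directed set, it does not depend on the choice of $A_0$.

\begin{lem}\label{lem.beta}
If $(\mathrm H)_{A_0}$ holds, then $\beta\colon\tilde k^\cont(A_0)\to\tilde k^{\cont,\an}(A_0)$ is a weak equivalence.
\end{lem}

\begin{proof}
By (K1) it suffices to show that $\bar k(A_0)\to\bar k^\an(A_0)$ is a weak equivalence. There is a first quadrant spectral sequence of pro-groups
\[
E^1_{pq}=\prolim{j}\bar K_q(A_0\langle\Delta^p_{\pi^j}\rangle)\Longrightarrow\bar k^\an_{p+q}(A_0),
\]
see \cite[Lem.~6.1]{KST1}. Eliminating $t_0$ identifies the tower $A_0\langle\Delta^p_{\pi^j}\rangle$ with the tower formed by $A_0\langle t_1,\dots,t_p\rangle$ and $\ut\mapsto\pi\ut$. By $(\mathrm H)_{A_0}$ and \eqref{eq.exc}, the simplicial pro-group $E^1_{\bullet q}$ is thus constant with value $\bar K_q(A_0)$. So our map is an isomorphism on homotopy pro-groups, and both sides are level-wise connective.
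\end{proof}

\begin{thm}\label{thm.comp}
If $(\ast)_{A_0,\pi}$ holds, then $c_A$ is a weak equivalence.
\end{thm}

\begin{proof}
By Lemmas~\ref{lem.starH} and~\ref{lem.beta} the map $\beta$ is a weak equivalence on every ring in $\mathcal R(A_0)$. The pro-spectrum $\Lambda^nE(A_0)$ is built by finite limits and colimits from values of $E$ on these rings. So $\Lambda^n\beta$ is a weak equivalence on $A_0$ for every $n$. Hence so is the colimit $\beta^{\mathrm B}$.
\end{proof}

\begin{cor}\label{cor.conn}
If $(\ast)_{A_0,\pi}$ holds, then assertions {\rm(i)--(iv)} of Theorem~\ref{thm.main} hold for $A$.
\end{cor}

\begin{proof}
Let $C_0\in\mathcal R(A_0)$ and $C=C_0[1/\pi]$. By Lemmas~\ref{lem.H} and~\ref{lem.starH} and by (K4), the functor $K_0$ is pro-homotopy invariant on $C$ in any number of variables. This is the hypothesis under which \cite[Lem.~6.4]{KST1} gives a weak fibre sequence
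\[
K^{\GL,\an}(C)\to\ka(C)\to K_0(C).
\]
Its first term is connected, so $\ka_0(C)\cong K_0(C)\cong\Kco_0(C)$. For $i>0$ it gives, together with (K1), (K3) and Lemma~\ref{lem.beta}, isomorphisms
\[
\ka_i(C)\cong KV^\an_i(C)\cong\tilde k_i^\an(C_0)\cong\tilde k_i^\cont(C_0)\cong\Kco_i(C).
\]
This proves (i) and (iii). All these isomorphisms are natural in $C_0$, so (ii) and (iv) follow from (K4).
\end{proof}

\begin{rmk}
For $A$ as in Theorem~\ref{thm.main}, the pro-spectra $\Kco(A)$ and $\Kco(A\langle\ut\rangle)$ are bounded below by Weibel vanishing; see \cite[Thm.~B]{KStT1} in case (b) and \cite{DYZ} in case (a). So the isomorphisms of (v) come from a weak equivalence of pro-spectra. This is the form in which pro-homotopy invariance is asked for in \cite{DYZ}.
\end{rmk}

\section{A counterexample}\label{sec.counter}

In this section we prove Theorem~\ref{thm.counter}. Gerritzen observed that the Picard group of a smoothing of a cusp is not invariant with respect to the unit disc, see the introduction of \cite{KST3}. We put infinitely many such smoothings, each worse than the previous one, into a single noetherian ring. For this we deform a ring of Hochster \cite{Hoc} which has infinitely many cusps.

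\subsection{Construction}

Let $\kappa_0$ be a complete discrete valuation ring in which $6$ is invertible, with prime element $\pi$, fraction field $\kappa$, and residue field $\tilde\kappa$. Put
\[
P=\kappa_0[x_n,y_n:n\ge1]/(y_n^2-x_n^3-\pi^{6n}:n\ge1).
\]
This is a free $\kappa_0$-module, and $\bar P=P/(\pi)\cong\tilde\kappa[s_n^2,s_n^3:n\ge1]$ is a domain. The ideals $\fp_n=(\pi,x_n,y_n)$ are prime. Let $W=P\setminus\bigcup_n\fp_n$, let $A_0$ be the $\pi$-adic completion of $W^{-1}P$, and let $A=A_0[1/\pi]$.

\begin{lem}\label{lem.ring}
The ring $A_0$ is noetherian of dimension two, and its maximal ideals are the $\fp_nA_0$. Its completion at $\fp_nA_0$ is
\[
B_n=V_n[[x,y]]/(y^2-x^3-\pi^{6n}),
\]
where $V_n$ is a complete discrete valuation ring with prime element $\pi$. The ring $B_n$ is normal, $\pi$ is a prime element of $B_n$, and $B_n[1/\pi]$ and $A$ are regular.
\end{lem}

\begin{proof}
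Let $\bar P_N\subset\bar P$ be the subring generated over $\tilde\kappa$ by the variables of index $\le N$. A non-zero element of $\bar P_N$ lies in no $\fp_n$ with $n>N$. Let $J\subset\bar P$ be an ideal contained in no $\fp_n$. Any one non-zero element of $J$ avoids all but finitely many $\fp_n$. So for large $N$ the ideal $J\cap\bar P_N$ is contained in no $\fp_n$. By prime avoidance it has an element outside $\fp_1,\dots,\fp_N$, and hence outside all $\fp_n$. This shows that the maximal ideals of $A_0/(\pi)=W^{-1}\bar P$ are given by the $\fp_n$.

Let $P^{(n)}\subset P$ be the $\kappa_0$-algebra generated by the variables of index $\ne n$. Let $V_n$ be the $\pi$-adic completion of its localization at the prime $(\pi)$. The local ring of $\bar P$ at $\fp_n$ is that of the cusp over the field $V_n/(\pi)$. So $W^{-1}\bar P$ has noetherian local rings of dimension one at its maximal ideals, and each non-zero element lies in finitely many maximal ideals. Such a ring is noetherian. As $A_0$ is $\pi$-adically complete and $\pi$-torsion free, it is noetherian of dimension two. The description of $B_n$ follows from $P=P^{(n)}[x,y]/(y^2-x^3-\pi^{6n})$.

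A non-regular prime of $B_n$ contains the derivatives $2y$ and $3x^2$, and then also $\pi$. So $B_n$ is a two-dimensional hypersurface which is regular away from its closed point, and hence normal. The quotient $B_n/(\pi)$ is a domain. Regularity of $A$ follows by faithfully flat descent from the $B_n[1/\pi]$.
\end{proof}

\subsection{Line bundles}

\begin{lem}\label{lem.bundle}
Let $j\ge0$ and $n=j+2$. There is an invertible $A\langle t\rangle$-module $L$ whose specializations at $t=0$ and at $t=\pi^j$ are not isomorphic after base change to $B_n[1/\pi]$.
\end{lem}

\begin{proof}
The elements
\[
a(t)=\pi^{2n+1}t,\qquad b(t)=\pi^{3n}(1+\pi^3t^3)^{1/2}
\]
of $\kappa_0\langle t\rangle$ satisfy $b^2=a^3+\pi^{6n}$. They define a section of the smooth curve $y^2=x^3+\pi^{6n}$ over $\kappa\langle t\rangle$. The ideal of this section is invertible. Let $L$ be its pullback to $A\langle t\rangle$ along $x\mapsto x_n$, $y\mapsto y_n$.

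Let $\tau\in\kappa_0$ and write $a=a(\tau)$, $b=b(\tau)$. The specialization of $L$ at $t=\tau$ becomes $I_\tau[1/\pi]$ over $B_n[1/\pi]$, where $I_\tau=(x-a,y-b)$ is a prime ideal of height one in $B_n$. As $B_n$ is normal and $\pi$ is prime, $B_n$ and $B_n[1/\pi]$ have the same divisor class group. So it suffices to show that the $B_n$-modules $I_0$ and $I_{\pi^j}$ are not isomorphic.

The sequence $x-a$, $y-b$ is regular in $V_n[[x,y]]$, and
\[
y^2-x^3-\pi^{6n}=(y+b)(y-b)-(x^2+ax+a^2)(x-a).
\]
So the relations between the two generators of $I_\tau$ are generated by this one and the Koszul relation. The first Fitting ideal of $I_\tau$ is therefore
\[
(x-a,\ y-b,\ y+b,\ x^2+ax+a^2)=(x-a,\ y,\ \pi^{3n}).
\]
The quotient by this ideal is $V_n/(\pi^{3n})$, and $x$ maps to $a$. Hence the Fitting ideal contains $x$ for $\tau=0$. It does not contain $x$ for $\tau=\pi^j$, since then $a=\pi^{3n-1}$.
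\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.counter}]
Consider the two maps of pro-rings
\[
e_0,e_1\colon\prolim{t\mapsto\pi t}A\langle t\rangle\to A
\]
given on the $j$-th term by $t\mapsto0$ and by $t\mapsto\pi^j$. Both are left inverse to the inclusion of $A$. So they agree on any functor which is pro-homotopy invariant on $A$. By Lemma~\ref{lem.bundle}, and since the class of a line bundle in $K_0$ determines it, they do not agree on $K_0$. This proves the first assertion.

Let $F$ be $\ka_0$ or $\Ka_0$. There is a natural map $\gamma\colon K_0\to F$, induced by $c$ in the second case. The functor $F$ is pro-homotopy invariant on $A$. For $\ka$ this holds on every Tate ring \cite[Prop.~6.3]{KST1}, and for $\Ka$ on every Tate ring with a noetherian ring of definition of finite dimension \cite[Cor.~2.7]{KST2}. Hence $\gamma e_0=\gamma e_1$.

Suppose that $F(A)$ is constant. Then this equality holds on the $j$-th term $K_0(A\langle t\rangle)$ for some $j$. Put $n=j+2$. The complete local ring $B_n$ is excellent, so $\gamma$ is an isomorphism for the Tate ring $B_n[1/\pi]$ by Theorem~\ref{thm.main}(b). By naturality, $t\mapsto0$ and $t\mapsto\pi^j$ induce the same map $K_0(A\langle t\rangle)\to K_0(B_n[1/\pi])$. This contradicts Lemma~\ref{lem.bundle}. The last assertion follows, since $\Kco_0(A)$ is constant by (K4).
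\end{proof}

\section{Singular affinoid algebras}\label{sec.converse}

In this section we prove Theorem~\ref{thm.converse}. Let $\kappa$ be a complete discretely valued field with ring of integers $\kappa_0$ and prime element $\pi$. Let $A$ be an affinoid $\kappa$-algebra, and let $A_0$ be a ring of definition topologically of finite type over $\kappa_0$. Then $A_0$ is excellent \cite[Prop.~3.1]{KST1} and of finite dimension. In both characteristics we show that a singularity yields a non-zero Hochschild class, which $(\mathrm H)_{A_0}$ would force to be infinitely divisible by $\pi$ inside a finite $A_0$-module.

\subsection{Characteristic zero}

We write $\HH$ and $\HN$ for Hochschild and negative cyclic homology over $\Q$. The argument is modelled on the description of $NK$-groups in \cite{CHWW}. We use two theorems. First, the fibre of the trace map $K\to\HN$ satisfies cdh descent on noetherian $\Q$-schemes, see \cite{CHSW} and \cite[App.~A]{LT}. Second, an excellent $\Q$-algebra of finite dimension all of whose groups $N_mK_i$ vanish is regular \cite[Thm.~B]{KStT2}.

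\begin{prop}\label{prop.char0}
If $\kappa$ has characteristic zero and $(\mathrm H)_{A_0}$ holds, then $A$ is regular.
\end{prop}

\begin{proof}
Let $X=\Spec(A)$, and let $Z$ be the reduced singular locus of $X_{\rm red}$. If $Z$ is empty, put $g=1$. Otherwise choose $g\in A_0$ such that $Z[1/g]$ is regular and non-empty. It suffices to show that $A[1/g]$ is regular, as this forces $Z=\emptyset$ and $g=1$.

Since $X$ is an excellent $\Q$-scheme, by \cite{Tem1}, \cite{Tem2} there is a projective morphism $Y\to X_{\rm red}$ with $Y$ regular, which is an isomorphism away from $Z$, and such that the reduced preimage of $Z$ is a strict normal crossings divisor $\bigcup_lE_l$. For a non-empty index set $I$ put $E_I=\bigcap_{l\in I}E_l$. Extend $Y$ to a projective $A_0$-scheme $\mathcal Y$. Let $\mathcal Z\subset\Spec(A_0)$ and $\mathcal E_I\subset\mathcal Y$ be the reduced closures of $Z$ and $E_I$. For a presheaf of spectra $F$ and a flat $A_0$-algebra $C$ let $F^\square(C)$ be the total fibre of
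\[
\xymatrix{
F(C)\ar[r]\ar[d]&F(\mathcal Z_C)\ar[d]\\
F(\mathcal Y_C)\ar[r]&\lim_IF(\mathcal E_{I,C}).
}
\]
If $C$ is a localization of a polynomial ring over $A$, then $F^\square(C)=0$ for every cdh sheaf $F$. Hence for such $C$
\begin{equation}\label{eq.KHN}
K^\square(C)\simeq\HN^\square(C).
\end{equation}

Let $H=\HH(-/A_0)$ be derived Hochschild homology over $A_0$. By properness the groups $H_i^\square(A_0)$ are finite $A_0$-modules. For $C=A_0$ and $C=A$ we define
\[
\theta\colon NK^\square_{i+1}(C)\to H^\square_{i+1}(C[t])\to H_i^\square(C)
\]
as the Dennis trace followed by the coefficient of $dt$ in the K\"unneth decomposition. It satisfies $\theta\circ[a]=a\theta$ for $a\in C$.

Let $M_i$ be the image of $\HH_i^\square(A)\to H_i^\square(A)$; it is an $A$-module. We claim that $M_i$ is the image of $\theta$ for $C=A$. The weight one summand $\Q t\oplus\Q\,dt$ of $\HH(\Q[t])$ is the free $S^1$-module $\Q[S^1]$. So $\HH^\square(A)\otimes\Q[S^1]$ is an equivariant summand of $\HH^\square(A[t])$, and the coefficient of $dt$ identifies its homotopy fixed points with $\HH^\square(A)[1]$. Thus $N\HN^\square_{i+1}(A)\to\HH^\square_i(A)$ is surjective, and the claim follows from \eqref{eq.KHN}.

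Next we show that $[\pi g]$ is nilpotent on each $N\bar K_i^\square(A_0)$. It suffices to check this for each scheme in the square. For $\Spec(A_0)$ it follows from $(\mathrm H)_{A_0}$. Each of the other schemes $\mathcal W$ becomes regular after inverting $\pi g$. So Proposition~\ref{prop.qe} and Theorem~\ref{thm.alg} apply, with the element $\pi g$, to the affine opens of $\mathcal W$ and of $\mathcal W[1/\pi]$. We conclude by Zariski descent and the localization sequence.

It follows that a power $[\pi g]^n$ maps $NK_{i+1}^\square(A)$ into the image of $NK_{i+1}^\square(A_0)$. Applying $\theta$, we see that $g^nM_i=(\pi g)^nM_i$ lies in the image of $H_i^\square(A_0)$. So $g^nM_i$ is a finite and $\pi$-divisible $A_0$-module. By Nakayama's lemma it vanishes. Thus $M_i[1/g]=0$ for all $i$.

Put $C=A[1/g]$. The spectrum $\HH^\square(C)=\HH^\square(A)[1/g]$ is bounded below, and
\[
H^\square(C)\simeq\HH^\square(C)\otimes_{\HH(C)}C.
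\]
Since $\HH(C)$ is connective with $\pi_0=C$, a lowest non-zero homotopy group of $\HH^\square(C)$ would map isomorphically to the corresponding group of $H^\square(C)$. But the image is $M_i[1/g]=0$. So $\HH^\square(C)=0$. By the K\"unneth formula $\HH^\square(C[\ut])=0$, and hence $K^\square(C[\ut])=0$ by \eqref{eq.KHN}, for any number of variables. As $\mathcal Y_C$, $\mathcal Z_C$ and the $\mathcal E_{I,C}$ are regular, all groups $N_mK_i(C)$ vanish. Therefore $C$ is regular.
\end{proof}

\subsection{Positive characteristic}

Here we adapt the argument with symbols of Geisser and Hesselholt \cite{GH}. We need the following theorem of Kerz, Strunk and Tamme \cite[Sec.~4]{KStT2}. For a noetherian $\F_p$-algebra $A$ one has $KH_r(A;\Z/p)=0$ if $r$ exceeds the $p$-dimension of $A$, which is the supremum of $\operatorname{ht}(\fp)+\dim\Omega_{k(\fp)}$ over the primes $\fp$. If $[\kappa:\kappa^p]=p^e$, an affinoid $\kappa$-algebra of dimension $d$ has $p$-dimension $d+e$, by Noether normalization and \cite[Sec.~2]{KStT2}.

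\begin{prop}\label{prop.charp}
If $\kappa$ has characteristic $p$ with $[\kappa:\kappa^p]=p^e$ and $(\mathrm H)_{A_0}$ holds, then $A$ is regular.
\end{prop}

\begin{proof}
By Lemma~\ref{lem.H} the hypothesis depends only on $A$ and passes to direct factors. So we may assume that $\Spec(A)$ is connected, of dimension $d$. Suppose that $A$ is not regular. An irreducible component of dimension $d$ then contains a non-regular closed point $\fm$ of $\Spec(A)$, for otherwise it would be a regular connected component. Put $L=A/\fm$, with ring of integers $L_0$. We have $\operatorname{ht}(\fm)=d$, so the exact sequence
\[
0\to\fm/\fm^2\to\Omega_A\otimes L\to\Omega_L\to0
\]
shows that $r=\dim_L(\Omega_A\otimes L)>d+e$.

Choose $u_1,\dots,u_r\in1+\pi A_0$ whose differentials form a basis of $\Omega_A\otimes L$, and derivations $D_1,\dots,D_r\colon A\to L$ with $\det(D_i(u_l))\ne0$. As $A_0$ is finite over its subring of $p$-th powers, $\Omega_{A_0}$ is a finite module. So we can arrange $D_i(A_0)\subset L_0$. The Dennis trace and the Hochschild cocycle
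\[
a_0\otimes\dots\otimes a_r\mapsto a_0D_1(a_1)\cdots D_r(a_r)
\]
define compatible homomorphisms
\[
K_r(A;\Z/p)\xrightarrow{\psi}L,\qquad K_r(A_0;\Z/p)\to L_0,\qquad K_r(A_0/(\pi^j);\Z/p)\to L_0/(\pi^j),
\]
the last one for $j$ divisible by $p$. Here the trace extends naturally to $K/p$ because Hochschild homology over $\F_p$ is an $\F_p$-module. For the symbol $\sigma=\{u_1,\dots,u_r\}$ we have $\psi(\sigma)=\pm\det(D_i(u_l)/u_l)\ne0$.

Let $A_0[\Delta_{\pi^j}]$ be the polynomial version of $A_0\langle\Delta_{\pi^j}\rangle$. After inverting $\pi$, all these simplicial rings are isomorphic to the standard one $A[\Delta]$. Since $KH_r(A;\Z/p)=0$, the class $\sigma$ dies in the $n$-skeleton of the realization of $K(A[\Delta])/p$ for some $n$. For a functor $F$ and an $A_0$-algebra $C$ let $\Phi_jF(C)$ be the fibre of the map from $F(C)/p$ to the $n$-skeleton of $F(C[\Delta_{\pi^j}])/p$. Consider the exact sequence of towers
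\[
\pi_r\Phi_jK(A_0)\to\pi_r\Phi_jK(A)\to\pi_{r-1}\Phi_j\bar K(A_0).
\]
The transition maps of the middle tower are bijective. The right tower is pro-zero, by $(\mathrm H)_{A_0}$ and the finite skeletal filtration. So the first map is surjective for every $j$.

Hence $\sigma$ lifts to a class $\sigma_j\in K_r(A_0;\Z/p)$ which dies in the realization of $K(A_0[\Delta_{\pi^j}])/p$. Sending all coordinates to zero defines a map of simplicial $A_0$-algebras $A_0[\Delta_{\pi^j}]\to A_0/(\pi^j)$. So $\sigma_j$ dies in $K_r(A_0/(\pi^j);\Z/p)$. We conclude that $\psi(\sigma)\in\pi^jL_0$ for all $j$ divisible by $p$. This contradicts $\psi(\sigma)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.converse}]
If $A$ is regular, so is $A\langle\ut\rangle$ \cite[Prop.~3.1]{KST1}. Hence (1) implies (2) by Theorem~\ref{thm.main}. By \cite[Cor.~2.7]{KST2} and induction on the number of variables, assertion (v) holds for $A$ with $\Ka$ in place of $\Kco$. So (2) implies (3). Finally, (3) implies (1) by Lemma~\ref{lem.H} and Propositions~\ref{prop.char0} and~\ref{prop.charp}.
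\end{proof}

\end{document}
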